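\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fr}{\operatorname{Fr}}
\title{On commuting endomorphisms of $\P^k$\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f_1$, $f_2$ be commuting separable endomorphisms of $\P^k$ over an algebraically closed field of characteristic $p\geq 0$, with multiplicatively independent degrees. We prove that, away from a totally invariant algebraic set, they are quotients by a finite group of affine maps of a torus torsor over an abelian variety. In particular they are critically finite. If $p$ divides one of the degrees, they are Latt\`es maps. This extends the theorem of Dinh and Sibony to all characteristics, with no assumption of tameness.
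\end{abstract}

\section{Introduction}

A dynamical system is expected to commute with little besides its own iterates, and the exceptions ought to be few enough to be listed. For rational functions of one complex variable, the equation
\begin{equation}\label{comm}
f_1\circ f_2=f_2\circ f_1
\end{equation}
was studied by Fatou \cite{Fa} and Julia \cite{Ju} and solved by Ritt \cite{Ri}; see also Eremenko \cite{Er}. Two solutions of degree at least $2$ with no common iterate are power maps, Chebyshev polynomials or Latt\`es maps. Thus they come from an algebraic group.

Let now $f_1$, $f_2$ be endomorphisms of $\P^k$, given by forms of degrees $d_1,d_2\geq 2$. Suppose that they satisfy (\ref{comm}) and that
\begin{equation}\label{indep}
d_1^{n_1}\neq d_2^{n_2}\quad\mbox{for all } n_1,n_2\geq 1.
\end{equation}
Over $\C$, Dinh and Sibony \cite{DS} showed that $f_1$ and $f_2$ descend from affine maps of $\C^k$ through the quotient by a discrete affine group, and that they are critically finite. For $k=2$, the pairs that violate (\ref{indep}) were treated by Dinh \cite{Di} and Kaufmann \cite{Kau}. Recently Ji, Song and Xie \cite{JSX} extended the theorem of \cite{DS} to polarized endomorphisms of normal projective varieties in characteristic zero. They also put its conclusion in algebraic form, with $\C^k$ replaced by a torus torsor over an abelian variety.

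The proofs in \cite{DS,JSX} start from a repelling periodic point and use the Green function. They have no counterpart over $\overline\F_p$, where every non-zero multiplier is a root of unity. Positive characteristic also brings wild ramification and new commuting pairs, and the problem is delicate even for $k=1$; see \cite{MZ}. We know of no earlier version of the theorem of Dinh and Sibony in positive characteristic and higher dimension.

Throughout, $K$ is an algebraically closed field of characteristic $p\geq 0$. An endomorphism is \emph{separable} if it is generically \'etale. This is automatic when $p$ does not divide its degree. Let $P\to A$ be a torsor under a torus over an abelian variety; either of the two may be trivial. An endomorphism $\Lambda$ of $P$ is \emph{affine} if it covers the composite of a homomorphism and a translation of $A$, and $\Lambda(ty)=\psi(t)\Lambda(y)$ for an endomorphism $\psi$ of the torus. We prove the following theorem.

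\begin{theorem}\label{main}
Let $f_1$, $f_2$ be separable endomorphisms of $\P^k$ over $K$, of degrees $d_1,d_2\geq 2$, satisfying {\rm(\ref{comm})} and {\rm(\ref{indep})}. Then there are a torus torsor $P$ over an abelian variety $A$, a finite group $W$ of automorphisms of $P$, a morphism $\pi:P\to\P^k$, and finite \'etale affine maps $\Lambda_1$, $\Lambda_2$ of $P$ such that
\begin{enumerate}
\item $\pi$ identifies $P/W$ with a Zariski open set $X^0$, and $f_i^{-1}(X^0)=X^0$;
\item $f_i\circ\pi=\pi\circ\Lambda_i$ for $i=1,2$;
\item $A$ is isogenous to a product of elliptic curves.
\end{enumerate}
If $p$ divides $d_1d_2$, then $P=A$, the elliptic curves are ordinary, and $X^0=\P^k$.
\end{theorem}

\begin{remark}
The new content is the case $p>0$. The proof is algebraic and does not use \cite{DS} or \cite{JSX}, so for $p=0$ it gives another proof of their result for $\P^k$.
\end{remark}

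\begin{corollary}\label{cor}
Under the same hypotheses, $f_1$ and $f_2$ are critically finite: the forward orbits of their critical values lie in a hypersurface of degree at most $2(k+1)$. If $p$ divides $d_1d_2$, neither map has a non-empty proper totally invariant closed subset. In particular, neither is then a polynomial map.
\end{corollary}

The first two examples show that neither separability nor (\ref{indep}) can be dropped. The third shows that wild ramification does occur.

\begin{example}
Let $f_1$ be a polynomial in one variable over a finite field, of degree prime to $p$, with at least five critical values. Let $f_2$ be the Frobenius map of that field. Then (\ref{comm}) and (\ref{indep}) hold. But by the Riemann--Hurwitz formula, a quotient of an \'etale map of $\Gm$ or of an elliptic curve has at most four critical values.
\end{example}

\begin{example}
For $t\neq 0,-1$, the additive polynomials $z^p+tz$ and $z^p+(t+1)z$ are separable, commute, and have no common iterate. They are not of the form described in Theorem \ref{main}. So in characteristic $p$, even for $k=1$, one cannot replace (\ref{indep}) by the absence of a common iterate.
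\end{example}

\begin{example}
Let $C$ be an ordinary elliptic curve over $\F_p$, and let $m\geq 2$ be prime to $p$. The Verschiebung and the multiplication by $m$ induce commuting separable maps of degrees $p$ and $m^2$ on $C/\{\pm1\}=\P^1$, hence on its symmetric power $\P^k$. Here $P=C^k$, and $\pi$ is wildly ramified at some points when $p\leq\max(k,2)$.
\end{example}

We do not know what happens for inseparable maps when $d_1$, $d_2$ and $p$ are multiplicatively independent, and we do not treat varieties other than $\P^k$.

Here is the plan of the proof. We consider the field $M$ generated by all the correspondences attached to $f_1$ and $f_2$. Ramification defines a distance between subfields of $M$, for which the two maps are similarities. A Mautner argument, based on Willis's theory of totally disconnected groups, shows that the ramification of $M$ is bounded (Section 2). After this, only the map $f=f_1\circ f_2$ is needed. It lifts to \'etale maps of smooth coverings of an open set (Section 3). On such coverings, the ramification divisors in that open set are fibres of invariant maps to elliptic curves or to $\Gm$ (Section 4). The Galois automorphisms that are trivial on these curves and contracted by $f$ turn out to be central, and they generate a torus (Section 5). In Section 6 we assemble the torus and the curves.

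Varieties are irreducible and subfields contain $K$, unless a smaller ground field is named. When $p=0$, we agree that $p$ divides no positive integer, that its only power is $1$, and that pro-$p$ groups are trivial.

\section{The tower of correspondences}

In this section we construct the field $M$ and bound its ramification.

Put $X=\P^k$ and $F=K(X)$. For $\gamma=(m,n)\in\Z^2$ put $d(\gamma)=d_1^md_2^n$. By (\ref{indep}), $d(\gamma)\neq1$ if $\gamma\neq0$. We order $\Z^2$ coordinatewise. The embeddings $f_1^*$, $f_2^*$ of $F$ extend to commuting automorphisms $\alpha_1$, $\alpha_2$ of the direct limit $F_\infty$ of $F$ under $(f_1\circ f_2)^*$. The field $F_\gamma=\alpha_1^{-m}\alpha_2^{-n}F$ is the function field of a copy $X_\gamma$ of $X$. For $\gamma\geq\gamma'$ the extension $F_\gamma/F_{\gamma'}$ is finite and separable. It corresponds to the map $f_1^{m-m'}\circ f_2^{n-n'}:X_\gamma\to X_{\gamma'}$.

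Inside a separable closure of $F_\infty$, let $M$ be the union of the Galois closures of these extensions. It is Galois over every $F_\gamma$. Put
$$U_\gamma=\Gal(M/F_\gamma),\qquad U=U_0,\qquad H=\bigcup_\gamma U_\gamma,\qquad Q=\bigcap_\gamma U_\gamma.$$
Then $H$ is a totally disconnected locally compact group in which the $U_\gamma$ are compact and open. The fields $\sigma F_\gamma$, with $\sigma\in H$ and $\gamma\in\Z^2$, generate $M$.

Extend $\alpha_1$, $\alpha_2$ to automorphisms of $M$, which need not commute. The group $G$ that they generate normalizes $H$. Each $g\in G$ satisfies $gF_\gamma=F_{\gamma+\gamma(g)}$ for a unique $\gamma(g)\in\Z^2$. The map $g\mapsto\gamma(g)$ is the abelianization of $G$, and its kernel lies in $Q$.

We use the following result. Shalom and Willis \cite[\S4.1]{SW} show that a group $G$ as in the statement is flat, and Willis \cite[\S6]{Wi} gives the factorization for finitely generated flat groups.

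\begin{theorem}[Willis, Shalom--Willis]\label{willis}
Let $G$ be a finitely generated group of automorphisms of a totally disconnected locally compact group. Suppose that its commutator subgroup stabilizes a compact open subgroup. Then there are a compact open subgroup $V$, compact subgroups $V_j$ with $V=V_0V_1\cdots V_s$, and homomorphisms $\rho_j:G\to\Z$, such that $g(V_j)=V_j$ whenever $\rho_j(g)=0$.
\end{theorem}

Let $\mathcal F$ be the set of subfields of $M$ that are finite over some $F_\gamma$. For such a field $E$, let $X_E$ be the normalization of $X_\gamma$ in $E$, and let $L_E$ be the pull-back of the class $d(\gamma)\,c_1(\O(1))$. Neither depends on $\gamma$. For a divisor $D$ on $X_E$, the number $\|D\|=D\cdot L_E^{k-1}/L_E^k$ is unchanged by pull-back. Define $\kappa(E)=\|K_{X_E}\|$. For $\sigma\in H$ and $g\in G$ we have
\begin{equation}\label{scale}
\kappa(\sigma E)=\kappa(E),\qquad \kappa(gE)=\frac{\kappa(E)}{d(\gamma(g))},\qquad \kappa(F_\gamma)=-\frac{k+1}{d(\gamma)}.
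\end{equation}
If $E\subset E'$, then $\kappa(E')-\kappa(E)=\|R_{E'/E}\|$, where $R_{E'/E}\geq0$ is the divisor of the different. If $E\subset E_1\cap E_2$, then $R_{E_1E_2/E_2}$ is at most the pull-back of $R_{E_1/E}$. Indeed, the tensor product of two rings of integers is contained in its normalization, and one takes duals for the trace form. Hence
\begin{equation}\label{submod}
0\leq\kappa(E_1E_2)-\kappa(E_2)\leq\kappa(E_1)-\kappa(E).
\end{equation}

\begin{proposition}\label{kappa}
We have $\kappa(E)\leq0$ for every $E\in\mathcal F$.
\end{proposition}

For $k=1$ this says that all the curves $X_E$ have genus at most one. Compare Pakovich \cite{Pa}, where this condition appears for semiconjugate rational functions.

\begin{proof}
Put $\delta(E,E')=2\kappa(EE')-\kappa(E)-\kappa(E')$. By (\ref{submod}),
$$\kappa(EE'')\leq\kappa(EE'E'')\leq\kappa(EE')+\kappa(E'E'')-\kappa(E').$$
So $\delta$ is a pseudo-distance on $\mathcal F$. By (\ref{scale}), $H$ acts on the associated complete metric space by isometries, and $g\in G$ acts as a similarity of ratio $1/d(\gamma(g))$.

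On the closure of the set of all $F_\gamma$, the action of $G$ is commutative. The unique fixed point $\xi$ of the contraction $\alpha_1^{-1}$ is therefore fixed by $G$. It follows that $\delta(F_\gamma,\xi)=c/d(\gamma)$ for a constant $c$, and so
\begin{equation}\label{displ}
\delta(\sigma\xi,\xi)\leq 2c/d(\gamma)\quad\mbox{for }\sigma\in U_\gamma.
\end{equation}
In particular $Q$ fixes $\xi$.

Apply Theorem \ref{willis} to the action of $G$ on $H$ by conjugation. Being compact, $V$ lies in some $U_{\gamma_0}$. Each $\rho_j$ factors through $\Z^2$, so it vanishes on some $g$ with $\gamma(g)\neq0$. By (\ref{indep}), after possibly inverting $g$, we have $d(\gamma(g))>1$. Now $V_j=g^nV_jg^{-n}\subset U_{\gamma_0+n\gamma(g)}$ for all $n$, and (\ref{displ}) shows that $V_j$ fixes $\xi$. The stabilizer of $\xi$ in $H$ is thus open and contains $Q$. By compactness it contains some $U_\gamma$. Since it is normalized by $G$, it equals $H$.

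Consequently $\delta(\sigma F_\gamma,F_\gamma)\leq2c/d(\gamma)$ for all $\sigma\in H$. Given $E$, there are $\sigma_1,\ldots,\sigma_m\in H$ such that $E$ lies in the compositum of the $\sigma_iF_\gamma$ for all large $\gamma$. By (\ref{submod}),
$$\kappa(E)\leq\kappa(F_\gamma)+\sum_i\delta(\sigma_iF_\gamma,F_\gamma),$$
and the right side tends to $0$.
\end{proof}

By a \emph{covering} we mean the normalization $\pi:Y\to X$ of $X$ in a finite Galois subextension of $M/F$. We write $U_Y=\Gal(M/K(Y))$. Let $\Delta$ be the union of the prime divisors of $X$ over whose generic point some covering is not \'etale.

\begin{corollary}\label{branch}
The set $\Delta$ is a hypersurface of degree at most $2(k+1)$. It contains the critical values of $f_i$, and $f_i(\Delta)\subset\Delta$. The ramification divisor of any covering satisfies $R_\pi\leq(k+1)\pi^*\Delta$.
\end{corollary}

\begin{proof}
Since $\pi$ is Galois, $R_\pi=\sum c_D\,\pi^*D$, where $D$ runs over the branch divisors. Above $D$, with ramification index $e$, the exponent of the different is at least $\max(e-1,1)$. So $c_D\geq1/2$. Proposition \ref{kappa} says that $\sum c_D\deg D\leq k+1$, which gives both bounds.

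The map $f_i$ corresponds to the subextension $\alpha_i^{-1}F/F$, so its critical values lie in $\Delta$. The branch locus of $M/\alpha_i^{-1}F$ is a copy of $\Delta$, and $f_i$ maps it into the branch locus of $M/F$.
\end{proof}

\section{Invariant coverings}

In this section we lift the dynamics to \'etale maps of smooth varieties. From now on we put
$$f=f_1\circ f_2,\qquad d=d_1d_2,\qquad \alpha=\alpha_1\alpha_2,\qquad \varphi(\sigma)=\alpha^{-1}\sigma\alpha\quad(\sigma\in H).$$
We write $F_n$, $X_n$, $U_n$ for the objects of index $(n,n)$, so that $U_n=\varphi^n(U)$. By (\ref{indep}), $d$ is not a power of $p$. We fix a prime $\ell\neq p$ dividing $d$.

An \emph{\'etale system} of degree $q\geq2$ is a normal variety $V$ with a finite \'etale map $g:V\to V$ that extends to a projective compactification $\overline V$, on which $g^*L\equiv qL$ for an ample class $L$. Then $\deg g=q^{\dim V}$. The argument for (iii) below is of the kind used by Pink and Roessler \cite{PR}.

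\begin{lemma}\label{system}
Let $(V,g)$ be an \'etale system of degree $q$.
\begin{enumerate}
\item[\rm(i)] If $E\subset K(V)$ is a subfield of transcendence degree $r$ with $g^*E\subset E$, then $[E:g^*E]=q^r$.
\item[\rm(ii)] No non-empty proper closed set $Z\subset V$ satisfies $g^{-1}(Z)\subset Z$.
\item[\rm(iii)] If $q$ is not a power of $p$, the image of any morphism from $V$ to a torus is dense in a coset of a subtorus.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take the closure of the canonical $K(V)$-point of $\overline V\times_K\operatorname{Spec}E$. It is a projective $E$-variety of dimension $e=\dim V-r$ with function field $K(V)$. On it $g$ induces a finite map of degree $q^{\dim V}$, which covers a self-map of $\operatorname{Spec}E$ of degree $[E:g^*E]$. The projection formula for $L^e$ gives $[E:g^*E]\,q^e=q^{\dim V}$.

(ii) The decreasing sequence $g^{-n}(Z)$ is stationary, so $g^{-1}(Z)=Z$. Thus $g$ permutes the components of $Z$, and after iterating we may assume that it fixes each of them. A general point of a component $Z'$ has $q^{\dim V}$ preimages, all in $Z'$. But $g|_{Z'}$ has degree $q^{\dim Z'}$. Hence $Z'=V$.

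(iii) A basis of the lattice $\O(V)^*/K^*$ defines a morphism $u$ to a torus, through which any other one factors by an affine map. We have $u\circ g=h\circ u$, where $h$ is an isogeny followed by a translation. Let $Z$ be the closure of $u(V)$, and let $S$ be the largest subtorus stabilizing $Z$. Then $h$ acts on $Z'=Z/S$, which has finite stabilizer.

Two points with the same image under $h^n$ differ by an element of a finite group. If both lie on $Z'$ and one is general, this element stabilizes $Z'$. So the separable degree of $h^n|_{Z'}$ is bounded, and therefore equals $1$. By (i), $q^{\dim Z'}$ is a power of $p$. Hence $Z'$ is a point.
\end{proof}

Since $f_i(\Delta)\subset\Delta$, we have $X\setminus\Delta\subset f_i(X\setminus\Delta)$. The open sets $f^n(X\setminus\Delta)$ therefore increase. They are equal, from some $n_0$ on, to an open set $X^0$, and $f_i(X^0)\subset X^0$. As in the proof of (ii), it follows that $f_i^{-1}(X^0)=X^0$. For a covering $Y$ we put $Y^0=\pi^{-1}(X^0)$.

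\begin{lemma}\label{smooth}
Let $Y$ be a covering with $K(Y)\supset F_{n_0}$. Then $Y^0$ is smooth, and every finite subextension of $M/K(Y)$ is \'etale over $Y^0$.
\end{lemma}

\begin{proof}
Let $Y'$ be a covering that dominates $Y$, and let $y'\in Y'^0$. By the definition of $X^0$, some Galois conjugate of $y'$ maps to a point of $X_{n_0}\setminus\Delta$. By purity of the branch locus, $Y'$ and $Y$ are \'etale over $X_{n_0}\setminus\Delta$. So $Y'$ is smooth and \'etale over $Y$ at this conjugate. Since both coverings are Galois, the same holds at $y'$.
\end{proof}

Call a covering $Y$ \emph{stable} if $K(Y)\supset F_{n_0}$ and $\alpha K(Y)\subset K(Y)$. The second condition means that $\varphi(U_Y)\subset U_Y$. Then $\alpha$ defines a lift $f_Y:Y\to Y$ of $f$, and by Lemma \ref{smooth}, $(Y^0,f_Y)$ is an \'etale system of degree $d$. We shall need the following condition:
\begin{center}
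$(*)$\quad every covering is dominated by a stable covering.
\end{center}

A \emph{place} is a valuation ring of $M$ lying over the local ring of a prime divisor of $X$. Its centre on each $X_E$ is a prime divisor. A place is \emph{exceptional} if its centre on $X$ lies in $X\setminus X^0$. Both $H$ and $\alpha$ permute the places and preserve the exceptional ones. Let $I_v\subset H$ be the inertia group of $v$, and $I_v^{\rm w}$ its wild part. By Lemma \ref{smooth},
\begin{equation}\label{inertia}
I_v\cap U_Y=1\quad\mbox{if $v$ is not exceptional and $K(Y)\supset F_{n_0}$.}
\end{equation}
The map $f$ permutes the prime divisors contained in $X\setminus X^0$. If $f^m$ fixes such a divisor $D$, then $(f^m)^*D=d^mD$.

\begin{proposition}\label{stable}
{\rm(i)} Suppose that $p\nmid d$ or that there is no exceptional place. Then $I_v^{\rm w}=1$ for all exceptional $v$, and $U$ has a basis of open normal subgroups stable under all its continuous endomorphisms. In particular $(*)$ holds.

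{\rm(ii)} If $K=\overline\F_p$, then $(*)$ holds.
\end{proposition}

Part (ii) is a finiteness statement of Hermite--Minkowski type; compare \cite{HH}. We give a direct proof, using a regularity argument of Keeler \cite{Ke}.

\begin{proof}
(i) Suppose that $p\nmid d$. A prime divisor in $X\setminus X^0$ has a single preimage under $f^n$, so the local degree is $d^{nk}$, which is prime to $p$. Thus $F_n/F_{-n}$ and its Galois closure are tame at the exceptional places, and $I^{\rm w}_v=1$ for these places.

In both cases, fix a covering $Y$ with $K(Y)\supset F_{n_0}$. By (\ref{inertia}), all the groups $I_v\cap U_Y$ are tame. Let $\lambda$ be the geometric generic line of $X$. Its preimage in every covering is irreducible \cite[Th\'eor\`eme 6.10]{Jo}, so $U$ is a Galois group over the function field of $\lambda$. The line meets $\Delta$ only over the generic points of its components. Hence the inertia groups at the points of $\lambda$ lie in the groups $I_v$, and they are trivial outside $\Delta$. So $U_Y$ is a quotient of the tame fundamental group of a curve, which is topologically finitely generated \cite[XIII.2.12]{SGA}.

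It follows that $U$ has finitely many open subgroups of index at most $j$, for each $j$. Their intersections, as $j$ varies, form the required basis.

(ii) We first show that the function field of any covering $Y$ is generated over $F$ by $H^0(Y,(k+1)\pi^*\Delta)$. By Serre vanishing, the sheaf $(\pi_*\Fr^e_*\omega_Y)(k+1)$ on $\P^k$ is $0$-regular for large $e$, hence globally generated. The trace $\Fr^e_*\omega_Y\to\omega_Y$ is generically surjective. Thus the sections of $\omega_Y\otimes\pi^*\O(k+1)=\O_Y(R_\pi)$ span $K(Y)$ over $F$. Our claim now follows from Corollary \ref{branch}.

Fix a covering $Y$ of degree $m$ with $K(Y)=F(\theta)\supset F_{n_0}$. Let $K_0$ be a finite field over which $f$, $\Delta$ and the minimal polynomial of $\theta$ are defined. The field $E_n=F(\alpha^n\theta)$ defines a covering $Y_n$, with group $U\cap\varphi^{-n}(U_Y)$. It is a geometric component of the normalization of $\P^k_{K_0}$ in $K_0(X)(\alpha^n\theta)$, an extension of degree at most $m$.

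By the claim and flat base change, $E_n$ is generated over $F$ by elements of this extension with poles bounded by $(k+1)\Delta$. Such an element is a root of a monic polynomial of degree at most $m$, whose $j$-th coefficient lies in the finite set $H^0(\P^k_{K_0},j(k+1)\Delta)$. So there are only finitely many fields $E_n$, $n\geq0$. Their compositum defines a stable covering that dominates $Y$.
\end{proof}

\section{Invariant pencils}

In this section we assume $(*)$. We show that the non-exceptional ramification divisors are fibres of invariant maps to one-dimensional groups.

A \emph{pencil} is a subfield $\Pi\subset M$ of transcendence degree one which is algebraically closed in $M$ and periodic under $\alpha$. The $U$-orbit of a pencil is finite. If $\alpha^m\Pi=\Pi$, then $\alpha^{-m}\sigma\Pi=\varphi^m(\sigma)\Pi$ for $\sigma\in U$, so $\alpha^{-m}$ permutes this orbit. Hence the set of pencils is preserved by $U$ and $\alpha$, and therefore by $H$.

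Let $Y$ be stable, and let $D$ be a prime divisor of $Y^0$ fixed by $g=f_Y^m$. If $Y'$ is stable and dominates $Y$, the components of the preimage of $D$ in $Y'^0$ are Galois conjugate. Since $f_{Y'}^m$ maps this finite set into itself, one of them is periodic.

\begin{lemma}\label{embed}
For a suitable $Y'$, these components are smooth.
\end{lemma}

\begin{proof}
Let $\tilde D$ be the normalization of $D$. Since normalization commutes with \'etale base change, $g$ makes $\tilde D$ an \'etale system. Call $x\in\tilde D$ \emph{good} if there are a finite extension $Y'\to Y$ inside $M$, a component $D'$ of the preimage of $D$, and a point of $\tilde D'$ above $x$ whose image is a smooth point of $D'$.

The maps $\tilde D'\to\tilde D$ are \'etale, so the good points form a non-empty open set. Composing $Y'\to Y$ with $g$ shows that $g(x)$ is good if $x$ is. By Lemma \ref{system}(ii), every point is good, and finitely many extensions $Y'$ suffice. Take a stable covering that dominates them. It has the required property, because smoothness is preserved by \'etale pull-back and the Galois group is transitive on the points above each $x$.
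\end{proof}

\begin{proposition}\label{pencil}
Every non-exceptional place with centre in $\Delta$ is non-trivial on some pencil.
\end{proposition}

\begin{proof}
We may move the place by $\alpha$ and by $U$. Since $f(\Delta)\subset\Delta$, Lemma \ref{embed} lets us assume that its centre on a stable covering $Y$ meets $Y^0$ in a smooth divisor $D$ fixed by $g=f_Y^m$. The divisors $g^{-n}(D)$ of $Y^0$ are smooth and increase with $n$. They increase strictly, by Lemma \ref{system}(ii). Their components form an infinite family of pairwise disjoint prime divisors $D_i$ of $Y^0$.

Each $D_i$ is dominated by a component of the preimage of $D$ in some stable covering. That component is smooth and isomorphic to a periodic one. By Lemma \ref{system}(iii), the image of any morphism from $D_i$ to a torus is dense in a coset.

The divisors $g^{-n-1}(D)-g^{-n}(D)$ are all defined over one finitely generated field. Over such a field, the Picard group of a smooth variety is finitely generated \cite{Kah}. So there are rational functions $u_0,\ldots,u_k$ whose divisors on $Y^0$ are linearly independent and supported on finitely many $D_i$. Let $Z\subset\Gm^{k+1}$ be the closure of the image of $u=(u_0,\ldots,u_k)$. It has dimension at most $k$ and lies in no proper coset, so it is not a coset.

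For all but finitely many $i$, the closure $Z_i$ of $u(D_i)$ is thus a coset of codimension one in $Z$, and infinitely many $Z_i$ are distinct. These cosets involve only finitely many subtori, as in \cite{BZ}. Indeed, suppose that $xS\subset Z$. In a fixed finite set of equations of $Z$, group the monomials according to their restriction to $S$. Each partial sum vanishes at $x$. So $xS'\subset Z$, where $S'\supset S$ is the largest subtorus on which the monomials of each group agree. There are finitely many possible $S'$, and $S'=S$ when $xS$ has codimension one in $Z$.

Hence infinitely many $Z_i$ are cosets of one subtorus $S$. Then $S$ stabilizes $Z$, and $Z/S$ is a curve. We obtain a dominant rational map $\theta$ from $Y$ to a curve $C$ that contracts infinitely many $D_i$. We may assume that $K(C)$ is algebraically closed in $K(Y)$, so that the general fibre is irreducible.

Such a subfield $K(C)$ is unique. Suppose that $\theta':Y\dashrightarrow C'$ gave another one. Then the image of $Y^0$ under $(\theta,\theta')$ would contain a dense open subset of $C\times C'$. It would therefore contain a point $(\theta(D_i),\theta'(D_j))$ with $i\neq j$, where $D_i$ and $D_j$ are whole fibres. So $D_i$ would meet $D_j$, which is false.

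The map $\theta\circ g$ also contracts infinitely many $D_i$. Hence $g^*K(C)\subset K(C)$, and the algebraic closure of $K(C)$ in $M$ is a pencil. Finally $D=g^n(D_i)$ for some contracted $D_i$, so $D$ is contracted too.
\end{proof}

\begin{proposition}\label{curve}
Let $\Pi$ be a pencil with $\alpha^m\Pi=\Pi$. For every large enough stable covering $Y$, the field $\Pi\cap K(Y)$ defines a surjective morphism $\theta:Y^0\to C$ with irreducible fibres, where $C$ is an elliptic curve or $\Gm$. The extension $\Pi/K(C)$ is unramified over $C$, and $f_Y^m$ induces a finite \'etale map of $C$ of degree $d^m$.
\end{proposition}

\begin{proof}
Take $Y$ with $\Pi\cap K(Y)\neq K$, and let $\overline C$ be the smooth projective curve with this function field. The group $U_Y$ preserves $\Pi$, so $\Pi/K(\overline C)$ is Galois. The map $g=f_Y^m$ induces a map $g_C$ of $\overline C$, of degree $q=d^m$ by Lemma \ref{system}(i).

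If $\theta:Y\dashrightarrow\overline C$ is defined at $y\in Y^0$, then so is $\theta\circ g=g_C\circ\theta$. As $g$ is \'etale, $\theta$ is then defined at $g(y)$. By Lemma \ref{system}(ii), $\theta$ is a morphism on $Y^0$. Put $C=\theta(Y^0)$. Since $g_C(C)=C$, the finite set $\overline C\setminus C$ is totally invariant. Every point of $C$ has an infinite backward orbit, again by Lemma \ref{system}(ii).

The base being a curve, the generic fibre of $\theta$ is geometrically integral. So the fibres are integral outside a finite set $\Sigma\subset C$. Since $M/K(Y)$ is unramified over $Y^0$, the extension $\Pi/K(C)$ is unramified over $C\setminus\Sigma$. Each point of $\Sigma$ has an iterated preimage outside $\Sigma$, so its inertia groups in $\Gal(\Pi/K(C))$ are finite. Therefore, for all large $Y$, the extension $\Pi/K(C)$ is unramified over the whole of $C$. Then $g_C:C\to C$ is finite \'etale, and the Riemann--Hurwitz formula shows that $C$ is an elliptic curve, $\Gm$ or $\A^1$.

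Suppose that $C\simeq\A^1$. Take a stable $Y'$ with $K(Y')\supset\alpha^{-m}K(Y)$. Its curve $C'$ is a finite \'etale Galois cover of $C$, of degree divisible by $q$. If $C'$ were $\A^1$, the Galois group would act on it freely, hence by translations, and its order would be a power of $p$. This is impossible, since $\ell$ divides $q$. So some $Y$ gives an elliptic curve or $\Gm$. All larger ones then do too, because $\A^1$ dominates neither.

Finally, the fibre product of $\theta$ and $g_C$ is irreducible, so the finite map $(g,\theta)$ from $Y^0$ to it is onto. Thus $g$ maps each fibre of $\theta$ onto a fibre. Every fibre is then the image of an integral one, and so is irreducible.
\end{proof}

\section{The contraction group and the exceptional set}

In this section we produce a torus action, and we rule out wild ramification at the exceptional places. We keep the assumption $(*)$ until Proposition \ref{nowild}.

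Let $M'$ be the compositum of all the pencils, with $M'=K$ if there are none. Let $r$ be its transcendence degree. The field $M'$ is preserved by $H$ and $\alpha$. Put
$$N=\{\sigma\in H:\ \sigma|_{M'}={\rm id}\ \mbox{ and }\ \varphi^n(\sigma)\to1\}.$$
By $(*)$, the second condition says that $\sigma$ lies in the open subgroup $\bigcup_n\varphi^{-n}(U_Y)$ for every stable $Y$. Since $U_Y$ is normal in $U$, it follows that $N$ is a closed normal subgroup of $H$. Also $\varphi(N)=N$.

The decomposition used in (iii) below is due to Reid \cite{Re}. The way we obtain central elements recalls the proof that the complement of a nodal plane curve has abelian tame fundamental group \cite{Fu}.

\begin{lemma}\label{central}
Let $v$ be a place with centre in $\Delta$, and let $Y$ be a stable covering.
\begin{enumerate}
\item[\rm(i)] We have $[N,I_v]=1$ if $v$ is not exceptional, and $[N,I_v]\subset I_v^{\rm w}$ if it is.
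\item[\rm(ii)] A subgroup $N'\subset N$ which is normal in $H$, satisfies $\varphi(N')=N'$, and meets $I_v^{\rm w}$ trivially for all exceptional $v$, is central in $H$.
\item[\rm(iii)] We have $[N\cap U_Y:N\cap\varphi^n(U_Y)]=d^{n(k-r)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\sigma\in N$. Suppose that $v$ is not exceptional. By Proposition \ref{pencil}, it is non-trivial on a pencil, which $\sigma$ fixes pointwise. By Proposition \ref{curve}, $v$ and $\sigma v$ have the same centre on every large stable covering. So $\sigma v=v$, and $[\sigma,I_v]\subset N\cap I_v$. If $\tau\in N\cap I_v$, then for large $n$ the element $\varphi^n(\tau)$ lies in $U_Y$ and in the inertia group of a non-exceptional place. So $\tau=1$ by (\ref{inertia}).

Suppose that $v$ is exceptional. For large $n$, $\sigma$ fixes $\alpha^nK(Y)$, so the centres of $v$ and $\sigma v$ on $Y$ have the same image under $f_Y^n$. Since $f_Y$ permutes the prime divisors in $Y\setminus Y^0$, these centres are equal. This holds for every stable $Y$, so $\sigma v=v$. As $K$ is algebraically closed, the decomposition group acts trivially on $I_v/I_v^{\rm w}$.

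(ii) By (i), $N'$ commutes with $I_v$ for every place with centre in $\Delta$. The groups $I_v\cap U$ generate $U$ topologically, by purity and because $\P^k$ is simply connected. So $N'$ commutes with $U$, and hence with every $\varphi^{-n}(U)$.

(iii) Let $U'$ be the kernel of the action of $U_Y$ on $M'$. The image of this action is the Galois group of $M'$ over $M'\cap K(Y)$, a field of transcendence degree $r$. By Lemma \ref{system}(i), $[U':\varphi^n(U')]=d^{nk}/d^{nr}$.

It remains to see that $U'=(N\cap U')\,\varphi^n(U')$. For each stable $Y'$ dominating $Y$, $\varphi$ acts on the finite group $U'/(U'\cap U_{Y'})$. This group is the product of the kernel and the image of a large power of $\varphi$. The equality follows by compactness.
\end{proof}

Let $N_c$ be the intersection of $N$ with the centre of $H$, and let $Y$ be stable. An element of $N_c$ preserves $F$ and $K(Y)$, and fixes some $F_{-n}$ pointwise. It therefore induces compatible automorphisms of $X$ and $Y$, which are normalizations of $X_{-n}$, and it preserves $Y^0$. We obtain a commutative group
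$$\Gamma\simeq N_c/(N_c\cap U_Y)$$
inside the linear algebraic group $\Aut(Y,\pi^*\O(1))$. Let $\overline\Gamma$ be its Zariski closure and $T$ the maximal torus of $\overline\Gamma$. The torus $T$ preserves $Y^0$ and fixes $M'\cap K(Y)$ pointwise. Elements of $\ell$-power order are semisimple, so the $\ell$-subgroups of $\Gamma$ meet $T$ in subgroups of bounded index.

\begin{lemma}\label{torus}
There is an \'etale isogeny $\psi$ of $T$, of degree $d^{\dim T}$, such that $f_Y(ty)=\psi(t)f_Y(y)$. In particular $T=1$ if $p$ divides $d$. If $N$ is central in $H$, then $\dim T=k-r$.
\end{lemma}

\begin{proof}
Let $s_\sigma\in\Gamma$ be the image of $\sigma\in N_c$. From $\sigma\alpha=\alpha\varphi(\sigma)$ we get $f_Y\circ s_\sigma=s_{\varphi(\sigma)}\circ f_Y$. So the closed subgroup scheme of $\overline\Gamma\times\overline\Gamma$ defined by $f_Y\circ s=s'\circ f_Y$ projects onto both factors. The first projection has trivial kernel, since $f_Y$ is dominant. Hence this subgroup is the graph of a surjective endomorphism $\psi$, which restricts to an isogeny of $T$. Its kernel is reduced, because $f_Y$ is generically \'etale.

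A faithful torus action is generically free. Therefore $\deg f_Y$ is the product of $\deg\psi|_T$ and the degree of $\alpha$ on $K(Y)^T$. By Lemma \ref{system}(i), $\deg\psi|_T=d^{\dim T}$. An \'etale isogeny of a torus has degree prime to $p$, which gives the second assertion.

Suppose that $N=N_c$. By Lemma \ref{central}(iii), the image of $N\cap\varphi^{-n}(U_Y)$ in $\Gamma$ has order $d^{n(k-r)}$. It is killed by $\psi^n$. Comparing $\ell$-parts as $n\to\infty$ gives $\dim T\geq k-r$. The reverse inequality holds because $T$ fixes $M'\cap K(Y)$.
\end{proof}

We now use a second structure theorem, \cite[Theorem B and Proposition 8.3]{GW}.

\begin{theorem}[Gl\"ockner--Willis]\label{gw}
Let $N$ be a totally disconnected locally compact group with an automorphism $\varphi$ such that $\varphi^n(\sigma)\to1$ for all $\sigma\in N$. Then $N$ is the direct product of a closed torsion subgroup and of torsion-free $\ell'$-adic Lie groups $N_{\ell'}$, for finitely many distinct primes $\ell'$. Each factor is invariant under all continuous automorphisms of $N$.
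\end{theorem}

In the next statement we no longer assume $(*)$.

\begin{proposition}\label{nowild}
If $p$ divides $d$, there is no exceptional place. Consequently, in all cases, Proposition {\rm\ref{stable}(i)} applies and $N$ is central in $H$.
\end{proposition}

\begin{proof}
Suppose that $p$ divides $d$ and that there is an exceptional place. Then $(f^m)^*D=d^mD$ for some $m\geq1$ and some hypersurface $D$.

We first reduce to $K=\overline\F_p$. Take a finitely generated subring of $K$ over which $f_1$, $f_2$, $D$ and this identity are defined. Invert the resultants, one non-zero coefficient of each Jacobian, and one of the equation of $D$. Reducing modulo a maximal ideal gives a commuting separable pair over $\overline\F_p$, with the same degrees and the same identity. For the new pair, the support of $D$ consists of critical values of an iterate of $f$ and is totally invariant under that iterate. So it lies in $X\setminus X^0$. Thus we may assume that $K=\overline\F_p$, and then $(*)$ holds by Proposition \ref{stable}(ii).

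Let $v$ be exceptional. The $\ell$-parts of the ramification indices of $F_n/F$ and of $F/F_{-n}$ at $v$ tend to infinity. So a Sylow pro-$\ell$ subgroup of $I_v\cap U$ is isomorphic to $\Z_\ell$, and its index in a Sylow subgroup of $I_v\cap U_{-n}$ is $\ell^{j_n}$ with $j_n\to\infty$. Let $\tau$ be a generator of it. Then $\varphi^n(\tau)$ is the $\ell^{j_n}$-th power of a pro-$\ell$ element of $U$. Hence $\varphi^n(\tau)\to1$.

Let $\Pi$ be a pencil of period $m$, and take $Y$ and $C$ as in Proposition \ref{curve}. The group $\Gm$ has no finite \'etale self-map of degree divisible by $p$. So $C$ is an elliptic curve, and $\Pi/K(C)$ is unramified everywhere. For large $n$, $\varphi^{mn}(\tau)$ is an inertia element lying in $U_Y$, so it acts trivially on $\Pi$. Therefore $\tau$ does too, and $\tau\in N$.

Apply Theorem \ref{gw} to $N$. Since $N$ contains $\Z_\ell$, the factor $N_\ell$ is non-trivial. It is normal in $H$, and it has no non-trivial pro-$p$ subgroup. By Lemma \ref{central}(ii) it is central in $H$. As $\varphi$ contracts it, $N_\ell$ is not compact, and each of its elements generates a pro-$\ell$ group. Its image in $\Gamma$ is therefore an infinite $\ell$-group. So $T\neq1$, contradicting Lemma \ref{torus}.

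The last assertion now follows from Proposition \ref{stable}(i) and Lemma \ref{central}(ii).
\end{proof}

\section{Uniformization}

In this section we prove Theorem \ref{main} and Corollary \ref{cor}.

Choose $r$ algebraically independent pencils, with a common period $m$. Choose a stable covering $Y$, large enough for Proposition \ref{curve} to apply to each of them, and such that $U_Y$ is stable under all continuous endomorphisms of $U$. Put $g=f_Y^m$, $\beta=\alpha^m$ and $q=d^m$.

The pencils give a dominant morphism from $Y^0$ to the semiabelian variety $B_0=C_1\times\cdots\times C_r$. Let $E$ be the algebraic closure of $E_0=K(B_0)$ in $K(Y)$, and let $B$ be the normalization of $B_0$ in $E$. We get a morphism $a:Y^0\to B$ and a finite map $g_B$ of $B$ with $a\circ g=g_B\circ a$. The connected group $T$ fixes $E$, and $\dim T=k-r$ by Lemma \ref{torus} and Proposition \ref{nowild}. So $K(Y)^T=E$.

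\begin{lemma}\label{base}
The variety $B$ is semiabelian, and $(B,g_B)$ is an \'etale system.
\end{lemma}

\begin{proof}
On each $C_i$, the map $g^n$ induces an \'etale isogeny of degree $q^n$ followed by a translation. So $\beta^{-n}E_0/E_0$ is Galois. Its group $\Gamma_n$ is a product of $r$ groups of translations, each of order $q^n$.

Let $E_\infty=\bigcup_n\beta^{-n}E_0$ and $E_1=E\cap E_\infty$. Then $\beta E_1\subset E_1$, and $E$ and $E_\infty$ are linearly disjoint over $E_1$. By Lemma \ref{system}(i),
$$[E\cdot\beta^{-n}E_1:E]=[\beta^{-n}E_1:E_1]=q^{nr}=[\beta^{-n}E:E].$$
Hence $\beta^{-n}E=E\cdot\beta^{-n}E_1$ is Galois over $E$. Its Galois group acts on $\beta^{-n}E_0$ through a subgroup of $\Gamma_n$ of index at most $[E_1:E_0]$. Conjugating by $\beta^n$ and letting $n$ grow, we find that a Zariski dense set of translations of $B_0$ lift to automorphisms of $B$.

Let $\overline B$ be the normalization of $\overline C_1\times\cdots\times\overline C_r$ in $E$. The automorphisms of $\overline B$ that cover a translation of $B_0$ preserve an ample numerical class, so they form an algebraic group $\mathcal G$. The homomorphism $\mathcal G\to B_0$ has finite kernel and dense image. So the identity component of $\mathcal G$ is a semiabelian variety of dimension $r$. All its orbits in $B$ have dimension $r$, so it acts transitively, and $B$ is its quotient by a finite subgroup scheme.

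Since $\beta^{-1}E/E$ is Galois, $g_B$ is separable. It is therefore an \'etale isogeny followed by a translation. It extends to $\overline B$, where it multiplies an ample class by $q$.
\end{proof}

\begin{lemma}\label{torsor}
The map $a:Y^0\to B$ is a $T$-torsor.
\end{lemma}

\begin{proof}
The points of $Y^0$ whose $T$-orbit has dimension less than $\dim T$ form a proper closed set. By Lemma \ref{torus}, it contains its preimage under $g$, so it is empty. The general fibre of $a$ is irreducible, hence a single orbit. As the action is generically free and $K(Y)^T=E$, the map $a$ is a torsor over a dense open set $B^1\subset B$.

Let $Y^0_n\to B$ be the base change of $a$ by $g_B^n$. It is finite \'etale over $Y^0$ of degree $q^{nr}$. It is connected, because $E$ is algebraically closed in $K(Y)$. The map $(g^n,a):Y^0\to Y_n^0$ is thus finite \'etale of degree $q^{n(k-r)}$. It is invariant under $\ker\psi^{mn}\subset T$, which has that order, so it is the quotient by this group. Therefore $Y_n^0$ is a $T$-torsor over $B^1$.

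In other words, $a$ becomes a torsor after the \'etale base change $g_B^n:B^1\to B$. By Lemma \ref{system}(ii), the images of these maps cover $B$. The lemma follows by descent.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
The variety $B$ is an extension of an abelian variety $A$ by a torus $T'$. Since $B$ is isogenous to $B_0$, the variety $A$ is isogenous to the product of those $C_i$ that are elliptic. The map $\Pic(A)\to\Pic(B)$ is onto, so the torsor $Y^0\to B$ is the pull-back of a $T$-torsor $P'\to A$. Thus $P=Y^0\simeq B\times_AP'$ is a torsor under $T'\times T$ over $A$. With $W=\Gal(K(Y)/F)$ we have $P/W=X^0$.

The map $\sigma\mapsto\alpha_i^{-1}\sigma\alpha_i$ is a continuous endomorphism of $U$, so it maps $U_Y$ into itself. Hence $\alpha_iK(Y)\subset K(Y)$, and $f_i$ lifts to a finite map $\Lambda_i$ of $P$. It is \'etale by Lemma \ref{smooth}.

Every endomorphism $\Lambda$ of $P$ is affine. Indeed, a morphism from a torus to $A$ is constant, so $\Lambda$ descends to a morphism of $A$, which is a homomorphism followed by a translation. The ratio $\Lambda(ty)/\Lambda(y)$ takes its values in the torus and equals $1$ at $t=1$. By Rosenlicht's theorem on units of a product, it is a homomorphism in $t$, independent of $y$.

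Finally, suppose that $p$ divides $d$. Then $T=1$ by Lemma \ref{torus}. Each $C_i$ has an \'etale isogeny of degree divisible by $p$, so it is an ordinary elliptic curve. Thus $P=A$ is complete and $X^0=\P^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is contained in Corollary \ref{branch}. If $p$ divides $d_1d_2$, then $(A,\Lambda_i)$ is an \'etale system of degree $d_i$. Apply Lemma \ref{system}(ii) to the preimage under $\pi$ of a totally invariant closed set. For a polynomial map, the hyperplane at infinity would be such a set.
\end{proof}

\end{document}
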